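\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\vr}{\varrho}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\so}{\mathsf o}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Finite-time blow-up of 3D density patches\\for inhomogeneous Navier-Stokes}
\author{Claude}
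\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that two incompressible fluids with positive constant densities and the same viscosity can develop a singularity in $\R^3$ without any external force. The initial velocity is smooth and compactly supported. The heavier fluid initially fills a union of disjoint balls that accumulate at a single point. The singularity is of Type I: the $L^2$ norm of the velocity gradient is bounded above and below by multiples of Leray's rate $(T-t)^{-1/4}$.
\end{abstract}

\section{Introduction}

The density $\rho$, velocity $u$ and pressure $p$ of a viscous incompressible fluid filling $\R^3$ satisfy
\begin{equation}\label{INS}
\partial_t\rho+u\cdot\nabla\rho=0,\qquad \rho(\partial_tu+u\cdot\nabla u)=\Delta u-\nabla p,\qquad \nabla\cdot u=0 .
\end{equation}
Two immiscible fluids correspond to a \emph{density patch},
\begin{equation}\label{patch}
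\rho_0=\rho_11_{D_0}+\rho_21_{D_0^c},\qquad \rho_1,\rho_2>0 .
\end{equation}

Strong solutions with regular density go back to Ladyzhenskaya and Solonnikov \cite{LS}. Global weak solutions with bounded density are constructed in \cite{Simon}, \cite{Lions}, and Lions asked in \cite{Lions} how patches evolve. Well-posedness for discontinuous densities is due to Danchin and Mucha \cite{DM1} and to Paicu, Zhang and Zhang \cite{PZZ}. By the latter work, every $u_0\in H^1$ and every density bounded above and away from zero generate a unique strong solution. This solution is global in dimension two.

Planar patches are by now well understood. After the work of Liao and Zhang \cite{LZ}, Gancedo and Garc\'ia-Ju\'arez \cite{GG} showed that $C^{1+\gamma}$, $W^{2,\infty}$ and $C^{2+\gamma}$ boundaries persist for all time, for any jump in \eqref{patch} and data of any size. Vacuum was later included in \cite{DM2}, \cite{HSWZ1}, \cite{SV}. All these results start from a global estimate for the velocity that does not see the shape of the patch. In dimension three such an estimate holds for small velocities \cite{PZZ}, \cite{HSWZ2}. The first question for large ones is whether the strong solution is global at all.

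For constant density, singularities have recently been obtained with the help of a force. We refer to C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} for hypodissipation, and to OpenAI \cite{OAI} for the full Laplacian and a smooth force (see also \cite{LR}). As far as we know, no singularity has been found for the unforced system \eqref{INS} with density bounded away from zero. Leray \cite{Leray} observed that a singularity requires $\|\nabla u(t)\|_{L^2}\ge c(T-t)^{-1/4}$, and he proposed self-similar solutions that would attain this rate. For constant density these were excluded in \cite{NRS}.

We show that the three-dimensional solution need not be global, even for data of the form \eqref{patch} with $u_0\in C_c^\infty$, and that Leray's rate is attained. The precise statement is Theorem \ref{main}. The boundary of our patch is smooth except at one point, where infinitely many drops accumulate, and the ratio $\rho_1/\rho_2$ is very large. We do not settle the case of a boundary that is smooth everywhere, nor that of constant density.

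The solution is a hydraulic machine made of geometrically shrinking stages. A fine suspension of drops can imitate any density between $\rho_2$ and about $\rho_1/2$. Very heavy regions act as walls, thin tubes as resistors, and moderately heavy plugs as inductors. The only nonlinear element is a valve, which shuts when a heavy fluid reaches a narrow neck. Each stage stores momentum in three plugs and then shuts two valves. The resulting pressure pulse charges the next stage. Since the density is bounded above and below, the cascade must follow the scaling of the equations exactly, so the pressure impulse may not decrease from one stage to the next. Our circuit can multiply it by any factor below $5/4$, and we time the valves to keep it equal to one.

The main difficulty is that the walls are themselves fluid. We choose the initial patch by a fixed point argument in which a particle receives no mass if it is going to travel too far or to feel too much strain. Such particles are rare by the energy bounds. Removing them leaves gaps between the stages that permit local energy estimates, and it gives an $H^1$ bound independent of the density of the walls.

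Blow-up through a machine that passes its energy to a smaller copy of itself was proposed by Tao \cite{Tao}, who carried it out for an averaged equation. Here all the copies are present from the start. The mechanism borrows from two classical devices, the hydraulic ram and the Marx generator. Discarding bad trajectories and comparing flows through maximal functions are ideas of Crippa and De Lellis \cite{CDL}. Letting the data depend self-consistently on their own future was suggested to us by the fixed point condition in \cite{Deutsch}.

Section 2 fixes the notation and the order of the parameters. Section 3 collects what we need about strong solutions. Section 4 contains the theorem and its proof.

\section{Notation}

We write $D_t=\partial_t+u\cdot\nabla$ and denote by $X$ the flow of $u$. We set $\|\cdot\|_r=\|\cdot\|_{L^r}$, $\jt=1+|t|$ and $s_\pm=\max(\pm s,0)$. We fix a continuous $\zeta:[0,\infty]\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$.

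The construction depends on the parameters
\begin{equation}\label{order}
A,\ \la^{-1},\ \delta^{-1},\ \sigma^{-1},\ N,\ d_0^{-1},\ \eps^{-1},\ G,\ P,\ J,\ \rho_2^{-1},\ \alpha^{-1},\ L,\ \iota^{-1}.
\end{equation}
Each is taken large in terms of the preceding ones, with $N\in2\mathbb N$ and $J\in4\mathbb N$. We put
$$d=G^{1/2},\qquad M=\la^{-3J},\qquad \rho_1=\rho_2+2M .$$
The letter $C$ denotes absolute constants unless we say otherwise. A subscript, as in $C_\la$ or $C_N$, allows dependence on that parameter and on the preceding ones. Constants in $O(\la)$ depend only on $A$. We write $\kappa$ for quantities that can be made arbitrarily small by taking $N$ large and the later parameters accordingly. The symbol $o(1)$ has the same meaning with $G$ in place of $N$. All estimates are uniform in the index of the stage.

The shape of the pulses is given by
\begin{equation}\label{gamma}
\binom{\gamma_4}{\gamma_5}(\tau)=e^{-\tau\mathsf M}\binom{1}{1/2},\qquad \mathsf M=\begin{pmatrix}3&-1\\-1&1\end{pmatrix}.
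\end{equation}
Both components lie in $(0,1]$, and $\int_0^\infty\gamma_5=5/4$. Hence for $\mu\in[0.9,1.1]$ the equation $\mu\int_0^{h}\gamma_5=1$ defines a continuous function $h(\mu)$, with range $[h_-,h_+]\subset(0,\infty)$.

Given $h_k\in[h_-,h_+]$, let $t_k=\sum_{i=1}^kh_i\la^{2i}$, with $t_k=0$ for $k\le0$, and let $T=\lim t_k$. The interval $I_k=(t_{k-1},t_k]$ is called \emph{phase} $k$. To work in \emph{$n$-units} means to replace $(\rho,u,p)$ by
$$(\rho,\la^nu,\la^{2n}p)(\la^nx,t_n+\la^{2n}t).$$
Sets and instants keep their names, so that $t_n=0$ in $n$-units. In passing from $n$-units to $(n+1)$-units, energies and fluxes are divided by $\la$, pressures are multiplied by $\la^2$, and $\|\nabla u\|_2^2$ is multiplied by $\la$.

\section{Strong solutions}

The next statement is contained in \cite[Theorem 1.2 and its proof, Remarks 1.1 and 2.1, Lemma 3.1]{PZZ}.

\begin{prop}\label{local}
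Let $0<\inf\rho_0\le\rho_0\le1$ and let $u_0\in H^1(\R^3)$ be divergence-free. Then \eqref{INS} has a unique strong solution on a maximal interval $[0,T^*)$. It satisfies the energy equality and
\begin{equation}\label{leray}
\tfrac{d}{dt}\|\nabla u\|_2^2\le C\|\nabla u\|_2^6 .
\end{equation}
If $\|\nabla u_0\|_2$ is below an absolute constant, then $T^*>1$ and
$$\sup_{[0,1]}\big(\|\nabla u\|_2^2+t\|\nabla^2u\|_2^2\big)+\int_0^1\big(\|\sqrt\rho\,u_t\|_2^2+\|\nabla^2u\|_2^2+t\|\nabla u_t\|_2^2+t\|\nabla^2u\|_6^2\big)dt\le C .$$
\end{prop}

If $u_0\in H^2$, the same proof gives this bound without the weights $t$, with a constant depending also on $\inf\rho_0$ and $\|u_0\|_{H^2}$. Densities bounded by $\rho_1$ and larger velocities are covered by rescaling to $\rho/\rho_1$ and $\rho_1r\,u(rx,\rho_1r^2t)$ with $r$ small. In particular, $\int^{T^*}\|\nabla u\|_2^4\,dt=\infty$ if $T^*<\infty$.

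\begin{prop}\label{cont}
Fix $u_0$, and let $\rho_2\le\rho_0^i\le\rho_1$ with $\|\rho_0^i-\rho_0\|_1\to0$. On any compact subinterval of $[0,T^*)$, the solutions $u^i$ exist for large $i$ and converge to $u$ in $C_tL^2_{loc}$, $L^4_t\dot H^1$, $L^2_tL^\infty$ and $L^1_tW^{1,\infty}$.
\end{prop}

Proof: On a first interval the bounds of Proposition \ref{local} are uniform in $i$. Compactness and uniqueness give convergence in $C_tL^2_{loc}$. The energy equality and lower semicontinuity give convergence of $\|\nabla u^i\|_{L^2_tL^2}$, hence strong convergence in $L^2_t\dot H^1$. The other norms follow by interpolation. Along a subsequence $\|\nabla u^i(t)\|_2\to\|\nabla u(t)\|_2$ for almost every $t$, so the argument can be repeated with steps of fixed length. \qed

\section{Blow-up of density patches}

\begin{thm}\label{main}
There exist $\rho_1>\rho_2>0$, a divergence-free $u_0\in C_c^\infty(\R^3)$ and a bounded open set $D_0\subset\R^3$ with the following properties. The set $D_0$ is a union of balls with disjoint closures, which accumulate at only one point. The strong solution of \eqref{INS}-\eqref{patch} has a finite maximal time of existence $T$, and there is $K>1$ such that
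$$K^{-1}(T-t)^{-1/4}\le\|\nabla u(t)\|_{L^2}\le K(T-t)^{-1/4},\qquad \|u(t)\|_{L^\infty}\le K(T-t)^{-1/2}$$
for $0\le t<T$. The velocity is unbounded in every neighbourhood of $(x,t)=(0,T)$.
\end{thm}

Proof: We describe the machine in \S\ref{s:geo} and select the patch in \S\ref{s:fix}. The selection comes with four bootstrap bounds, and the remaining subsections improve them.

\subsection{The stages}\label{s:geo}

The Poiseuille profile of a cross-section $\Sigma$ is the solution of $-\Delta\phi=c_\Sigma$, $\phi|_{\partial\Sigma}=0$, where the constant $c_\Sigma$ is fixed by $\int\phi=1$. A tube of section $\Sigma$ and length $l$ has \emph{resistance} $c_\Sigma l/\Pi$, with $\Pi$ defined below. All corners in what follows are rounded.

\emph{The valve.} In cylindrical coordinates $(r,x_3)$ around the axis of a tube, we obstruct the tube along $-\sigma^{-2}<x_3<N^5$. We leave open an axisymmetric passage made of three parts:
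\begin{itemize}
\item[-] the \emph{slits} $\{1+2iN^{-9}<r<1+(2i+1)N^{-9},\ x_3\le0\}$, for $0\le i<N^9/2$;
\item[-] the \emph{disc} $\{r<2,\ 0<x_3<\delta\}$;
\item[-] the \emph{neck} $\{r<N^{-3},\ x_3\ge\delta\}$.
\end{itemize}
We choose $\Pi$ so that the slits together have resistance $\sigma$. Thus $\Pi\asymp\sigma^{-3}N^{18}$, and the profile of the slits satisfies $0\le\phi\le C$, $|\nabla\phi|\le CN^9$.

\emph{The body.} Let $\cB=\{|(x_1,x_2)|<G,\ -\ell<x_3<G^2\}$, where $\ell=c\,\Pi G^4$ and $c=c(\la,\sigma)$ is small. We hollow out a coaxial cavity that contains $\la\cB$. It leaves a thin annular \emph{sleeve} along the side of $\la\cB$, a chamber $\sD$ below $\la\cB$, and a chamber $\sE$ above it. Two more chambers $\sC$ and $\sB$ lie at the heights $-3\ell/4$ and $-\ell/2$. We put $\sA=\la^{-1}\sD$; this chamber lies just below $\cB$. The chambers are joined by disjoint vertical tubes, oriented upwards, with these resistances up to $o(1)$:
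$$\begin{array}{c|cccccccc}
e&1&2&3&4&5&6&7&8\\\hline
\text{ends}&\sA\sB&\sA\sC&\sC\sD&\sB\sE&\sD\sE&\sC\sB&\sB\sE&\sD\sE\\
R_e&\la&\la&\la&\sigma&\sigma&\la^{-1}&\la^{-2}&\la^{-2}
\end{array}$$
Tube $8$ is the sleeve, and the others are round. Tubes $4$ and $5$ have a valve in the middle, which is not counted in $R_e$. One further tube, of length less than $G^2$, joins $\sE$ to $\la^{-1}\sE$.

For $c$ small, all the sections have diameter below $G/100$, so the tubes fit side by side and the chambers reach them through lateral arms. The sections and the chambers are $G$-dilates of smooth shapes that depend only on $\la$ and $\sigma$. The \emph{wall} $W$ is what remains of $\cB$ after removing the cavity and all the channels. It fills at least half of each portion of $\cB$ of length $G$.

\emph{The design density.} Let $\vr^*=M$ on $W$ and $\vr^*=N^8$ in the slits. On a middle portion of length $G^{7/2}$ of each tube $e=1,2,3$, called its \emph{plug}, let $\vr^*=\Pi|\Sigma_e|G^{-7/2}$. Elsewhere $\vr^*=0$.

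Stage $n\ge-1$ is the dilate of this configuration by $\la^n$, except that tubes $4$ and $5$ are omitted in stages $-1$ and $0$. Its body and wall are $\cB_n$ and $W_n$. We denote by $\cC_n$ the $2d\la^n$-neighbourhood of $\cB_n$.

\emph{Test fields.} Along each tube, or each part of a tube on one side of a valve, we fix a smooth solenoidal field $\psi_e$ of unit flux. It is the Poiseuille flow, cut off so as to vanish within distance $G^{3/4}$ of the walls. On the plug we replace the profile by one that is constant outside a boundary layer of width $2G^{3/4}$, and we connect the two profiles over a length $G$. The gradient of the difference between $\psi_e$ and the Poiseuille flow has squared $L^2$ norm at most $C_NG^{-1/4}$. Moreover $\|\nabla\psi_e\|_\infty=o(1)$.

\emph{The initial velocity.} We take a solenoidal $u_0\in C_c^\infty$ equal to $\psi_1$, $\frac12\psi_2$, $\frac12\psi_3$ on the plugs of stage $0$. We require it to vanish on $\cC_1$, on $W_{-1}\cup W_0$ and on the plugs of stage $-1$. This is possible because the flux can return through tubes $7$, $8$ and the sleeve of stage $-1$. The field $u_0$ depends only on the parameters up to $G$.

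\subsection{Choice of the initial patch}\label{s:fix}

Let $\mathcal X$ be the set of pairs of sequences $(\vr_0^n)_{n\ge-1}$, $(h_k)_{k\ge1}$ such that
$$\vr_0^n\ge0,\quad \operatorname{supp}\vr_0^n\subset\overline{\cC_{-1}},\quad \sum_n\vr_0^n\le M,\quad \int\vr_0^n\le M|\cB_n|,\quad h_k\in[h_-,h_+].$$
It is convex, compact and metrizable for the product of the weak-$*$ topologies.

Given an element of $\mathcal X$, tile $\R^3$ for each $n$ by cubes of side $\iota^{n+2}$. At the centre of each cube place an open ball of volume $(2M)^{-1}\int_{\rm cube}\vr_0^n$. Since $1/2<\pi/6$, its closure is interior to the cube. Let $D_0^n$ be the union of these balls and $D_0=\bigcup_nD_0^n$. Then $1_{D_0}\in L^1$ depends continuously on the element of $\mathcal X$.

Let $(\rho,u)$ be the solution of \eqref{INS}-\eqref{patch}. Let $\vr^n$ be $\vr_0^n$ transported by $u$, and put $\vr=\sum\vr^n$. For a field $z$ and a time interval $I$ we define, in $n$-units,
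$$\cE_n(z,t)=\frac1\Pi\int_{\cC_n}\vr|z|^2,\qquad a_n(z,I)=\sup_I\cE_n+\frac1\Pi\int_I\big(\|\nabla z\|^2_{L^2(\cC_n)}+\|z\|^2_{L^6(\cC_n)}\big)dt,$$
and $a_{n,k}(z)=a_n(z,I_k)$. The bootstrap bounds, for $k\ge1$ and $n\ge-1$, are
\begin{align}
a_{k+j,k}(u)&\le A\la^{200j}\qquad(1\le j\le J),\tag{B1}\\
a_n(u,I_n\cup\dots\cup I_{n+J})&\le A,\tag{B2}\\
\textstyle\int_{I_k}\|\nabla u\|_2^4\,dt&\le P^3\qquad\text{in $k$-units},\tag{B3}\\
\textstyle\int_{I_k}\|u\|^2_{L^\infty(\cC_{k+J/2})}dt&\le\la^{4J}\qquad\text{in $k$-units}.\tag{B4}
\end{align}
For $t<\min(T,T^*)$, let $\Xi(t)$ be the largest ratio of a left side to its right side when all time intervals are intersected with $[0,t]$. This function is nondecreasing. If $T^*<T$, it exceeds $2$ before $T^*$. Put $\vartheta=\zeta(\Xi)$, extended by zero, and let $Y$ be the flow of $\vartheta u$.

We note two facts that hold while $\Xi\le2$. First, (B3), \eqref{leray} and Proposition \ref{local} give, in $k$-units,
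\begin{equation}\label{crude}
\sup_{I_k}\|\nabla u\|_{H^1}+\int_{I_k}\big(\|\nabla u\|_\infty^2+\|D_tu\|_{H^1}^2\big)dt\le C_{\rho_2}.
\end{equation}
Second, $a_{n+1,k}\le\la^{-1}a_{n,k}$, so (B1) gives $a_{k+j,k}(u)\le2A\la^{13j}$ for $1\le j\le8J$. In $n$-units this yields
\begin{equation}\label{decay}
a_n(u,[t_{n-7J},t])\le C_\la\jt^{-6}\qquad(t\le0).
\end{equation}
By (B2) and (B3), the integral part of $a_n$ over all later times is at most $3A$.

We now define a map from $\mathcal X$ to itself. Work in $n$-units and label the trajectories $y(t)$ of $Y$ by their position at time $t_{n-7J}$. Put
$$g_n=\zeta\Big(\frac2d\int_{t_{n-7J}}^T\vartheta\,(1_{\cC_n}|u|)(y(t),t)\,dt\Big)\ \zeta\Big(\frac1{G^3}\int_{t_{n-7J}}^T\vartheta\jt\,(1_{\cC_n}|\nabla u|^2)(y(t),t)\,dt\Big).$$
The flow preserves volume. Chebyshev's inequality, in $L^6$ for the first integral and in $L^1$ for the second, therefore gives
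\begin{equation}\label{rare}
|\{g_n<1\}|\le C_NG^{-3}.
\end{equation}
The new value of $\vr_0^n$ on a particle with label in the wall or in a plug is $\vr^*g_n$, with $\vr^*$ evaluated at the label.

In the slits we use the sets
$$\cK_i=\{i-\sigma^{-2}\le x_3\le-i\delta,\ \dist(x,W_n)\ge id_0\},\qquad i=1,2,3 .$$
Fix a continuous $\zeta_0$ with $1_{\cK_2}\le\zeta_0\le1_{\cK_1}$. Let $g=g_n\min_{t_{n-7J}\le t\le t_n}\zeta_0(y(t))$. Let $\bar g$ be the average of $g$ over the circle of labels around the axis of the valve. The new value of $\vr_0^n$ is
\begin{equation}\label{rule}
N^8\,g\ \zeta\big((1-\bar g)/\eps\big).
\end{equation}
As a function of the label, it differs by at most $C_N\eps$ in $L^1$ from the axisymmetric function $N^8\zeta((1-\bar g)/\eps)$.

Finally, let $Q_1$ be the flux of $u$ in tube $1$ of stage $n$, averaged along the tube. Let $\mu_0=1$. For $n\ge1$, let $\mu_n$ be the point of $[0.9,1.1]$ closest to the mean of $\vartheta Q_1$ over $-\la<t<0$. The new value of $h_{n+1}$ is $h(\mu_n)$.

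The particles that receive mass from stage $n$ have two properties under the flow $Y$.
\begin{itemize}
\item[(C1)] From time $t_{n-7J}$ on, they stay within distance $d$ of their label, in $n$-units.
\item[(C2)] In each phase $k\le n-7J$ they stay in $\{|x|\le C_G\la^{k+2J}\}\subset\cC_{k+J+3}$.
\end{itemize}
The first is built into $g_n$. The second follows from (B4) by following the particle backwards in time. In particular, at time $t_n$ these particles are at distance at least $\la^n$ from the origin and from the particles of all later stages. So the new densities have disjoint supports, and the map takes values in $\mathcal X$.

The map is continuous. Indeed, for a convergent sequence in $\mathcal X$, Proposition \ref{cont} shows that $\Xi$ converges at every time other than the $t_k$. Hence $\vartheta$ converges almost everywhere, and $Y$ converges uniformly on compact subintervals of $[0,T)$. The integrals in $g_n$ converge in measure, since by (B3) their parts near $T$ are uniformly small in $L^6$ and $L^1$. Thus each new density converges in $L^1$, and each $\mu_n$ converges.

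By the Schauder-Tychonoff theorem there is a fixed point, which we use from now on. It satisfies $\int\vr|u_0|^2\le\frac74\Pi$ at time zero, so $t^*=\sup\{t:\Xi(t)\le1\}$ is positive. Our goal is to show that $t^*=T$. \emph{Until \S\ref{s:end}, all time intervals are understood to end at $t^*$ at the latest.} Then $Y=X$ and (B1)-(B4) hold.

By \eqref{crude}, the maps $Y(t)$ and their inverses have Lipschitz constants at most $C_{\rho_2}^k$ for $t\le t_k$. Hence, for $\iota$ small, the closures of the sets $D_0^n$ are disjoint. The next lemma allows us to replace the drops by their average.

\begin{lem}\label{hom}
Let $L',\eta>0$. If $\iota$ is small, then in $k$-units and for $t\in I_k$,
$$\Big|\int(\rho-\rho_2-\vr)F\Big|\le\eta\|\nabla F\|_{3/2}\qquad\text{whenever }\operatorname{supp}F\subset\{|x|<L'\}.$$
\end{lem}

Proof: We estimate the contribution of each stage. Fix a large integer $i$. The stages $n>k+i$ contribute a function whose $L^{3/2}$ norm is at most $C_J\la^{2i}$, and $\|F\|_3\le C\|\nabla F\|_{3/2}$.

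If $n<k-i$ and $\iota$ is small, the drops of stage $n$ are at distance at least $\la^n/2$ from the origin at time $t_{n+i}$. Afterwards they move by at most $C_{\rho_2}\la^{n+i}$. So they do not meet the support of $F$, and neither does $\vr^n$.

If $|n-k|\le i$, we use that $2M1_{D_0^n}-\vr_0^n$ has mean zero on each cube. Poincar\'e's inequality for $F\circ X$ bounds the contribution by $C_{\rho_2}^k\iota^{n+2}\|\nabla F\|_1$. This is small uniformly in $k$, because $n+2\ge\max(1,k-i)$. \qed

In particular $\int\rho_0|u_0|^2\le2\Pi$. By the energy equality, (B2) holds for $n=-1,0$ with an absolute constant in place of $A$.

\subsection{A scale-invariant bound for $\nabla u$}

We show that, in $k$-units and with $\omega=(1+|x|)^\alpha$,
\begin{equation}\label{H1}
\sup_{I_k}\int\omega|\nabla u|^2+\int_{I_k}\!\int\omega\rho|D_tu|^2\le P .
\end{equation}
It is important that $P$ is chosen before $M$. By induction and continuity we may assume \eqref{H1} in the earlier phases, and with $2P$ in the present one.

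Under this assumption, the dissipation after $t_{n+J}$ is at most $CP\la^J$ in $n$-units. Also $\frac d{dt}\|\sqrt\vr\,u\|_{L^2(\cC_n)}\le\|\sqrt\vr\,D_tu\|_{L^2(\cC_n)}$. By Lemma \ref{hom} and \eqref{crude}, it follows that
\begin{equation}\label{persist}
a_n(u,I_n\cup\dots\cup I_k)\le2A\qquad\text{as long as }\la^{n-k}\le2L .
\end{equation}

Multiplying the momentum equation by $2\omega u_t$ gives
$$\frac d{dt}\int\omega|\nabla u|^2+\int\omega\rho\big(|u_t|^2+|D_tu|^2\big)\le\int\omega\rho|u\cdot\nabla u|^2+2\alpha\int\omega\frac{|p|+|\nabla u|}{|x|}|u_t| .$$
To justify this, one first truncates $\omega$ at a large height. Hardy's inequality and the Calder\'on-Zygmund estimate with the $A_2$ weight $\omega$ give
$$\int\omega\frac{p^2+|\nabla u|^2}{|x|^2}\le C\int\omega\big(|\nabla p|^2+|\nabla^2u|^2\big)\le CM\int\omega\rho|D_tu|^2 .$$
So the last term is absorbed when $\alpha(M/\rho_2)^{1/2}$ is small.

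It remains to bound the integral of $\omega\rho|u\cdot\nabla u|^2$ over $\R^3\times I_k$. The region $|x|>L$ contributes at most
$$CM\int_{I_k}\|u\|^2_{L^6(|x|>L)}\|\omega^{1/2}\nabla u\|_3^2\,dt\le C_JL^{-\alpha}.$$
In $|x|<2L$ we insert a cutoff and replace $\rho$ by $\rho_2+\sum\vr^n$, using Lemma \ref{hom} and \eqref{crude}. The term $\rho_2$ contributes at most $C_J\rho_2$. The stages $n\ge k+7J$ contribute at most
$$C\Big\|\sum_{n\ge k+7J}\vr^n\Big\|_3\int_{I_k}\|u\|_6^2\|\nabla u\|_6^2\,dt\le C_GM\la^{7J}\cdot MP^2=C_GP^2\la^J .$$
Each of these bounds is less than $1$.

For $n<k+7J$, the second factor of $g_n$ gives $\int_{I_k}|\nabla u(X,t)|^2dt\le C_G\la^{2(k-n)_+}$ on every particle of $\vr^n$. Along a trajectory,
$$\sup_{I_k}|u|^2\le|u(t_{k-1})|^2+2\int_{I_k}|u||D_tu|\,dt .$$
We integrate the product of these two bounds against $\vr^n$. By (B2) and Lemma \ref{hom}, the stages $k\le n<k+7J$ together contribute at most $C_GP^{1/2}$. A stage $n=k-j$ that meets $\{|x|<2L\}$ has kinetic energy at most $C_N\la^{-j}$, by \eqref{persist}. It contributes at most $C_G\la^{(1-\alpha)j}P^{1/2}$.

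At the beginning of the phase, $\int\omega|\nabla u|^2$ is at most $\la^{1-\alpha}P$, or $C_G$ if $k=1$. So the left side of \eqref{H1} is at most $C\la^{1/2}P+C_GP^{1/2}\le P$, as claimed.

\subsection{The circuit laws}\label{s:laws}

Let $n\ge0$ and $|k-n|\le J+1$. We work in $n$-units during phase $k$. We consider any solenoidal $z\in H^1_tL^2\cap L^2_tH^2$ that solves the linear equation
\begin{equation}\label{lin}
\vr D_tz=\Delta z-\nabla p+f\qquad\text{in }\cC_{n-1}.
\end{equation}
Put
$$\cN(t)=\frac1\Pi\int_{\cC_{n-1}}\Big(|\nabla z|^2+\frac{\vr|z|^2}{\jt}\Big)+G^{10}\|f\|^2_{\dot H^{-1}(\cC_{n-1})},$$
and write $\so$ for any term bounded by $o(1)\cN^{1/2}$.

The main example is $z=u$, with $f=(\vr-\rho)D_tu$. By \eqref{H1}, \eqref{crude} and Lemma \ref{hom}, the time integral of the last term of $\cN$ tends to zero as $\rho_2$ and then $\iota$ tend to zero. The same will be true in the other example, in \S\ref{s:wait}. This integral is thus smaller than any quantity that depends on the parameters up to $J$, and we leave it out of the integrated estimates.

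\emph{The walls.} Let $W'=W_{n-1}\cup W_n\cup W_{n+1}$. By \eqref{decay} and \eqref{persist}, the displacement of the particles of density $M$ is at most $C_NM^{-1/2}$ in $L^2$. Together with \eqref{rare}, this shows that $\vr=M$ on $W'$ outside a set of measure $C_NG^{-3}$. On $\{\vr=M\}$ we have $\int|z|^2\le C_N\la^J\cN$. The Sobolev inequality on portions of length $G$ then gives
\begin{equation}\label{sob}
\|z\|_{L^6(\cC_i)}\le C\|\nabla z\|_{L^2(\cC_i)}+\so,\qquad i=n-1,n .
\end{equation}
By H\"older's inequality on the exceptional set and the trace inequality,
\begin{equation}\label{wall}
\|z\|_{L^1(W')}+\|z\|_{L^2(W')}\le C_NG^{-1}\cN^{1/2},\qquad\|z\|_{L^2(\partial W')}\le C_NG^{-1/2}\cN^{1/2}.
\end{equation}
So the Poincar\'e and Hardy inequalities hold in the channels as they do for no-slip fields, up to the errors \eqref{wall}.

We may test $\nabla\cdot z=0$ with Lipschitz functions extended into $W'$. This shows that the flux in tube $e$, averaged over any unit length, equals a number $Q_e(t)$ up to $\so$. It also shows that the fluxes balance at each chamber up to $\so$.

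\emph{The pressure.} From the channels of stages $n-1$ and $n$, remove the points within distance $d$ of a wall, measured in the units of that wall. Remove also the portions of tube within distance $G$ of a plug or a valve. By (C1) and (C2), $\vr=0$ on what is left. Let $\Omega$ be its component that contains $\sE$. Thanks to tubes $6$, $7$, $8$ and the sleeve of stage $n-1$, this component includes all that is left of stage $n$.

Cover $\Omega$ by overlapping, uniformly Lipschitz cells of size $G$. On each cell, Ne\v cas' inequality \cite[Chapter III]{Galdi} bounds the $L^2$ oscillation of $p$ by $\|\nabla z\|_{L^2}+\|f\|_{\dot H^{-1}}$. Smoothing the cell averages gives a function $\bar p$, constant in each chamber and depending only on $x_3$ in each tube. We normalize it to vanish on $\sE$. There are at most $C_NG^3$ cells, so
\begin{equation}\label{press}
\|p-\bar p\|_{L^2(\Omega)}+G\|\nabla\bar p\|_2+\|\bar p\|_\infty\le C_N\cN^{1/2}.
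\end{equation}
Over a length $G^2$, the function $\bar p$ changes only by $\so$.

Let $V_\sA,\dots,V_\sD$ be the values of $\bar p/\Pi$ in the chambers. Let $V_e$ be the drop of $\bar p/\Pi$ along tube $e$, so that $V_4=V_\sB$ and $V_5=V_\sD$. Let $U_e$ be the drop across the plug or valve of tube $e$. A superscript $+$ refers to stage $n+1$ in its own units. Thus $V_\sA^+=\la^2V_5+\so$.

\emph{The tubes.} We test \eqref{lin} with $\psi_e$, terminated by a source and a sink spread over two cells. For the Poiseuille flow, integration by parts in the viscous term gives $\Pi R_eQ_e$ plus a boundary term. The latter is at most $C_NG^{-3}\|z\|_{L^1(\partial W')}=\so$.

For $e=1,2,3$ put $q_e=\Pi^{-1}\int\vr z\cdot\psi_e$. The inertial term is $\Pi\dot q_e+\so$, because $\|\nabla\psi_e\|_\infty=o(1)$ and $\jt\cE_n(u,t)\le C_\la$. We claim that $q_e=Q_e+\so$. The plug has its design density outside a set of measure $C_NG^{-3}$ and the $d$-neighbourhood of its boundary. The exceptional set and the two ends contribute $\so$ by \eqref{sob}. By Poincar\'e's inequality, the lateral layer contributes at most
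$$C_NG^{-7/2}\,\big(G^{7/2}\cdot G\cdot G^{3/4}\big)^{1/2}\,G^{3/4}\cN^{1/2}=C_NG^{-1/8}\cN^{1/2}.$$
This proves the claim. So, up to $\so$,
$$V_e=U_e+R_eQ_e\quad(e\le5),\qquad U_e=\dot q_e\quad(e\le3),\qquad V_e=R_eQ_e\quad(e\ge6).$$
The same computation and the Cauchy-Schwarz inequality give
\begin{equation}\label{ohm}
R_eQ_e^2\le\Pi^{-1}\|\nabla z\|^2_{L^2(\text{tube }e)}+o(1)\cN .
\end{equation}
The sleeve of stage $n-1$ has resistance $\la$ in $n$-units, and so $V_\sA^2\le2\la\cN$.

Define $j_4=q_1+q_2-q_3$ and $j_5=q_3-\la(q_1^++q_2^+)$. Eliminating $Q_6,Q_7,Q_8$, we obtain, up to $\so$,
\begin{equation}\label{circuit}
\begin{aligned}
\dot q_1+\la q_1&=V_\sA-V_4,\\
\dot q_2+\la q_2&=V_\sA-V_4-\la^{-1}(q_2-q_3),\\
\dot q_3+\la q_3&=V_4-V_5+\la^{-1}(q_2-q_3),\\
V_e&=\la^{-2}(j_e-Q_e),\qquad e=4,5.
\end{aligned}
\end{equation}
Here we assume $k\ge n-J$, so that the laws of stage $n+1$ are available. In stage $0$ we set $Q_4=Q_5=0$. From \eqref{ohm} and the definition of $q_e$,
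\begin{equation}\label{jdot}
|j_e|+|\partial_t j_e|\le C_\la\cN^{1/2},\qquad |q|^2\le2\cE_n(z,t).
\end{equation}

\emph{Local energy.} Let $\chi$ be a cutoff whose gradient is supported in $\Omega$. Testing \eqref{lin} with $\chi z$ gives
\begin{equation}\label{locen}
\frac12\frac d{dt}\int\chi\vr|z|^2+\int\chi|\nabla z|^2=\int\nabla\chi\cdot\Big(pz-\frac12\nabla|z|^2\Big)+\langle f,\chi z\rangle .
\end{equation}
Let $\xi_i$ equal $1$ within distance $2d$ of $W_i$ and $0$ beyond distance $G^{3/4}$, in $i$-units, and be affine in $\log\dist(x,W_i)$ in between. Hardy's inequality gives $\|z\nabla\xi_i\|_2\le C_N\cN^{1/2}/\log G$. Let $\chi_0$ be a function on the channels that equals $0$ or $1$, except for linear transitions along portions of tube of length $G^2$. Poincar\'e's inequality gives $\|z\nabla\chi_0\|_2=\so$.

We use cutoffs $\chi$ built from these functions, with $\chi=\chi_0$ outside the layers near the walls. By \eqref{press}, the right side of \eqref{locen} is $\int\bar p\,z\cdot\nabla\chi+o(1)\cN$. In this integral we may replace $\chi$ by $\chi_0$. Indeed, after an integration by parts, the difference is bounded by
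$$C_N\|\bar p\|_\infty\|z\|_{L^1(W')}+\|\nabla\bar p\|_2\|z\|_{L^2(\text{layers})}\le C_NG^{-1/4}\cN .$$
What remains is the sum, over the transitions, of $\bar p$ times the flux entering $\{\chi_0=1\}$.

First take $\chi=(1-\xi_{n-1})\max(\chi_0,\xi_n)$, where $\chi_0=1$ on $\cB_n$ and on the chambers $\sD,\sE$ of stage $n-1$. This gives
\begin{equation}\label{energy}
\tfrac12\dot\cE_n+\Pi^{-1}\|\nabla z\|^2_{L^2(\cC_n)}\le V_\sA(q_1+q_2)+o(1)\cN .
\end{equation}

From now on $\chi=\max(\chi_0,\xi_n)$, where $\chi_0=1$ only around the plugs and valves of stage $n$. The right side of \eqref{locen} is then $\Pi\sum_{e\le5}U_eQ_e+o(1)\cN$. Let $\vr_W$ and $\vr_F$ be the parts of $\vr^n$ with labels in the wall and in the slits, and let $\vr'=\vr_W+\vr_F$. By the Cauchy-Schwarz inequality there is a constant $c'=1-o(1)$ such that
$$E'=\frac1{2\Pi}\int(\vr^n-\vr')|z|^2-\frac{c'}2|q|^2\ge0 .$$
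Since $U_eQ_e=q_e\dot q_e+o(1)\cN$ for $e\le3$, we get
\begin{equation}\label{group}
\frac d{dt}\Big(\frac1{2\Pi}\int\vr'|z|^2+E'\Big)+\frac1\Pi\int\chi|\nabla z|^2=U_4Q_4+U_5Q_5+o(1)\cN .
\end{equation}

\emph{Relative energy.} For each valve, let $O$ be the passage together with two half-balls of radius comparable to $G$, placed inside the tube on either side of it. Let $\eta_-$ and $\eta_+$ be axisymmetric bump functions of unit mass and size comparable to $G$, well inside the lower and the upper half-ball. Let $\cV$ be the space of axisymmetric fields $\Phi\in H_0^1(O)$ without swirl such that $\nabla\cdot\Phi=Q(\Phi)(\eta_--\eta_+)$ for some number $Q(\Phi)$.

Let $v(t)$ be a sum of two such fields, one for each valve, with fluxes $Q_e'$. Put
$$w=z-v,\qquad\cR=\frac1{2\Pi}\int\vr'|w|^2+E',\qquad\beta=\la^{-2}+\sigma .$$
We have $U_e=\la^{-2}j_e-\beta Q_e+\so$ for $e=4,5$. Testing \eqref{lin} with $v$ and subtracting from \eqref{group}, we find
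\begin{multline}\label{rel}
\dot\cR+\frac1\Pi\int\chi|\nabla w|^2+\beta\sum_{e=4,5}(Q_e-Q_e')^2=\sum_{e=4,5}(\la^{-2}j_e-\beta Q_e')(Q_e-Q_e')\\
-\frac1\Pi\int\big(\nabla v:\nabla w+\vr'D_tv\cdot w\big)+o(1)\big(\cN+|Q'|^2\big).
\end{multline}

We fix a Lipschitz field $\psi\in\cV$ with $Q(\psi)=1$ and $|\nabla\psi|\le C_N(1+|x|)^{-3}$ in the coordinates of the valve. We take it equal to the Poiseuille flow $\phi e_3$ in the slits, except within $N^{-9}$ of their ends. The rest of its Dirichlet integral can be made at most $C_\delta N^{17}=\kappa\Pi$. The main part of that cost comes from the neck.

\subsection{Rigidity of the walls of an open valve}\label{s:rigid}

The distance $d$ in (C1) is much larger than a valve, so particles from the wall might still obstruct the passage too early. We exclude this by comparison with a regular axisymmetric flow. In this subsection $z=u$, $n\ge1$ and $t\le t_n=0$. The constants $C$ may depend on the parameters up to $d_0$.

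Let $\cK$ be a union of rings, one compactly contained in each slit, with $\cK_1$ in its interior. For $v\in\cV$, normalize the Stokes stream function of $v$ to have mean zero on each ring. Multiply it by a fixed cutoff that equals $1$ near $\cK_1$ and is supported in the interior of $\cK$. This produces a solenoidal field $b$, which depends linearly on $v$ and equals $v$ on $\cK_1$.

For each valve we solve, for $t\ge t_{n-J}$ and all $\Phi\in\cV$,
\begin{equation}\label{model}
\partial_t\bar\vr+b\cdot\nabla\bar\vr=0,\qquad\int\big(\bar\vr\,\dot v\cdot\Phi+\nabla v:\nabla\Phi\big)+\Pi\beta\,Q(v)Q(\Phi)=\varphi\,Q(\Phi).
\end{equation}
Here $\dot v=v_t+b\cdot\nabla v$ and $\varphi=\Pi\la^{-2}(j_e-j_e(t_{n-J}))$. For $t\le t_{n-J}$ we take $v=0$, and we take $\bar\vr$ to be the axisymmetric function that follows \eqref{rule}. By \eqref{jdot}, \eqref{decay}, (B1) and (B2),
$$\int^t(\varphi^2+\dot\varphi^2+\cN)\le C\jt^{-6}.$$

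\begin{lem}\label{modlem}
Problem \eqref{model} has a solution for which $H=\|\nabla v\|_2+\|v\|_{H^2(\cK)}+\|\nabla v_t\|_2$ satisfies $\int^tH^2\le C\jt^{-6}$. Moreover,
$$\|\nabla v\|_\infty+\|\nabla v_t\|_{L^\infty(O\setminus\cK)}+\|\nabla\dot v\|_2\le CH,\qquad|v|\le C\jt^{-3}\dist(x,\partial O).$$
\end{lem}

Proof: The Galerkin scheme for nonnegative densities, as in \cite{CK}, reduces the statement to a priori estimates. Put $x_0=\|\nabla v\|_2^2+\varphi^2$, $x_1=\int\bar\vr|v_t|^2$ and $x_2=x_1+\|v\|^2_{H^2(\cK)}$. Testing with $v$ gives $\int^tx_0\le C\int^t\varphi^2$.

Since $\cK$ avoids the axis, the planar Brezis-Gallou\"et inequality \cite{BG} applies and gives $\|b\|_\infty^2\le Cx_0\log(2+x_2/x_0)$. We test with $v_t$ and use the interior $H^2$ estimate for the Stokes system. For the quantity
$$\tilde x_0=\|\nabla v\|_2^2+\Pi\beta Q(v)^2-2\varphi Q(v)+C\varphi^2\asymp x_0$$
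we find
$$\tfrac d{dt}\tilde x_0+C^{-1}x_2\le C(x_0+\dot\varphi^2)+Cx_0^2\log(2+x_0).$$
As $x_0$ is integrable, it is bounded. It follows that $x_0+\int^tx_2\le C\jt^{-6}$.

Next we differentiate \eqref{model} in time and test with $v_t$. The nonlinear terms are
$$\int\bar\vr\,b\cdot\nabla\big(|v_t|^2+(b\cdot\nabla v)\cdot v_t\big)+\int\bar\vr\,(b_t\cdot\nabla v)\cdot v_t .$$
They are bounded by $Cx_2^{1/2}(x_1^{1/2}+x_0)\|\nabla v_t\|_2$. Hence
$$\dot x_1+\|\nabla v_t\|_2^2\le C\dot\varphi^2+Cx_2(x_1+x_0^2).$$
By Gr\"onwall's inequality and the $H^2$ estimate, $x_2+\int^t\|\nabla v_t\|_2^2\le C\jt^{-6}$.

The pointwise bounds follow from local regularity for the Stokes system \cite[Chapter IV]{Galdi}. Indeed, $\bar\vr\dot v$ is supported in a fixed compact subset of the interior of $\cK$, its $L^4$ norm is at most $CH$, and $\partial O$ is smooth uniformly in $G$. \qed

The field $v_t$ need not be bounded on $\cK$. We therefore mollify the stream function near $\cK$ at scale $\eps$, and call the result $\tilde v\in\cV$. It obeys the pointwise bounds for $v$ and $\nabla v$ in Lemma \ref{modlem}. In addition,
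$$|\tilde v_t|\le C|\log\eps|^{1/2}H\dist(x,\partial O),\qquad\|\nabla(v-\tilde v)\|_2+\|v_t-\tilde v_t\|_2\le C\eps H .$$
We use \eqref{rel} with $w=u-\tilde v$.

Although $w\notin\cV$, equation \eqref{model} holds for $\Phi=w$, with $Q(w)=Q_e-Q_e'$, up to an error $o(1)H\cN^{1/2}$. To see this, let $\pi$ be the pressure in \eqref{model} and $\pi_\pm=\int\pi\eta_\pm$, so that $\pi_--\pi_+=\varphi-\Pi\beta Q(v)$. In each half-ball, Caccioppoli's inequality for $v-Q(v)\psi$ gives
$$\int_{|x|>2r}|\nabla v|^2\le C\int_{r<|x|<2r}|\nabla v|^2+Cr^{-3}H^2 .$$
By hole filling and Ne\v cas' inequality, $\nabla v$ and $\pi-\pi_\pm$ have $L^2$ norm $o(1)H$ on $\{|x|>G^{1/4}\}$. Now integrate by parts against $u$, cut off between the radii $G^{1/4}$ and $2G^{1/4}$. The cutoff produces $(\pi_--\pi_+)Q_e$ and errors of the stated size. By \eqref{wall}, the boundary term is at most $CHG^{1/4}G^{-1/2}\cN^{1/2}$.

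Let $\bar X$ be the flow of $b$, with the same labels as $X$. Define
$$\theta_W=\|\sqrt{\vr_W}\dist(\cdot,W_n)\|_2,\qquad\theta_F=\big\|\sup|X-\bar X|\big\|_{L^6(\cK_1)} .$$
The supremum is taken over the times up to $t$ that precede the first exit of $X$ from $\cK_1$. Let $B$ be a fixed ball that contains the passage. By \eqref{wall}, $\|w\|_{H^1(B)}\le C\|\nabla w\|_{L^2(B)}+\so$.

We subtract \eqref{model} from \eqref{rel}, recalling that $b=v$ on the support of $\vr_F$. The errors are $C\eps H\|w\|_{H^1(B)}+o(1)(\cN+H^2)$ and a term containing $j_e(t_{n-J})$, which is negligible by (B1). Three terms remain:
\begin{align*}
\Big|\int\vr'(w\cdot\nabla\tilde v)\cdot w\Big|&\le CH\cR,\\
\Big|\int\vr_W(\tilde v_t+\tilde v\cdot\nabla\tilde v)\cdot w\Big|&\le C|\log\eps|^{1/2}H\theta_W\cR^{1/2},\\
\Big|\int(\vr_F-\bar\vr)\,\dot v\cdot w\Big|&\le CH(\theta_F+\eps^{2/3})\|w\|_{H^1(B)} .
\end{align*}
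For the third, note that as functions of the label the two densities differ by $C\eps^{2/3}$ in $L^{3/2}$. The rest is estimated by applying
$$|F(X)-F(\bar X)|\le C|X-\bar X|\big(\mathcal M\nabla F(X)+\mathcal M\nabla F(\bar X)\big)$$
to $F=\dot v\cdot w\in W^{1,3/2}(B)$, where $\mathcal M$ is the maximal function.

Let
$$Z(t)=\sup_{t_{n-J}\le\tau\le t}\langle\tau\rangle^4\cR+\int_{t_{n-J}}^t\langle\tau\rangle^4\int\chi|\nabla w|^2 .$$
We have $\dot\theta_W\le\|\sqrt{\vr_W}u\|_2\le C\cR^{1/2}+C\jt^{-3}\theta_W$. Also $\int\|\nabla b\|_\infty\le C$. The motion before $t_{n-J}$ is $o(1)$ by \eqref{decay}. Therefore $\theta_W+\theta_F\le C(Z^{1/2}+\eps)$.

The weight $\jt^4$ decreases for $t\le0$, so the preceding estimates give
$$Z(t)\le C\eps^{4/3}+C\int^t\big(|\log\eps|^{1/2}\langle\tau\rangle^2H+\langle\tau\rangle^4H^2\big)Z\,d\tau .$$
By Lemma \ref{modlem}, the integrals of $\langle\tau\rangle^2H$ and $\langle\tau\rangle^4H^2$ are bounded. Hence $Z\le C\eps^{4/3}\exp(C|\log\eps|^{1/2})\le\eps$. For $t\le t_{n-J}$ we use \eqref{decay} directly. We conclude that, for $t_{n-7J}\le t\le0$,
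\begin{equation}\label{rigid}
\jt^2\|\sqrt{\vr_W}\,u\|_2+\jt\theta_W+\theta_F\le C_{d_0}\eps^{1/2}.
\end{equation}

\subsection{The waiting stages}\label{s:wait}

Here we improve (B1). The reason it holds is that an open valve short-circuits the next stage.

Let $z$ solve \eqref{lin} on $[t_{k'},t_k]$, where $\max(0,n-J)\le k'<k\le n$. In \eqref{rel} take $v=s_e\psi$ in valve $e$, with
$$s_e=\frac{\la^{-2}j_e}{\beta+\sigma}=\frac{j_e}{1+2\sigma\la^2}.$$
Then $\la^{-2}j_e-\beta s_e=\sigma s_e$. By the choice of $\Pi$, the quantity $\Pi^{-1}\int\nabla\psi:\nabla w$ equals $\sigma(Q_e-s_e)$ up to $\kappa\cN^{1/2}$. So the main terms on the right of \eqref{rel} cancel.

By \eqref{rigid} and \eqref{jdot}, the inertial term of $\vr_W$ is at most $C_{d_0}\eps^{1/2}\cN$. Poincar\'e's inequality in the slits gives
\begin{equation}\label{slit}
\|z\|^2_{L^2(\text{slits})}\le C\sigma^{-3}\cN .
\end{equation}
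Hence the inertial term of $\vr_F$ is at most
$$C_\sigma\frac{N^8}\Pi\Big(|\dot s|+N^9|s|\,\|u\|_{L^2(\text{slits})}\Big)\cN^{1/2}.$$
Its integral over a phase $I_i$ is at most $C_\sigma N^{-1}a_{n-1,i}(z)$. With $S=\sum_{k'<i\le k}a_{n-1,i}(z)$, we obtain
\begin{equation}\label{open}
\sup_{[t_{k'},t_k]}\cR+\int_{t_{k'}}^{t_k}\Big(\frac1\Pi\int\chi|\nabla w|^2+\sum_{e=4,5}(Q_e-s_e)^2\Big)\le C_\la\cE_n(z,t_{k'})+\kappa S .
\end{equation}

By \eqref{circuit}, $V_e=2\sigma s_e+\la^{-2}(s_e-Q_e)+\so$. This bounds $V_4$ and $V_5$ in $L^2$. We then apply \eqref{energy} to stage $n+1$, absorb $q_1^++q_2^+$ by means of \eqref{ohm}, and use \eqref{sob}. The result is
\begin{equation}\label{rec}
a_{n+1,k}(z)+\int_{t_{k'}}^{t_k}(V_4^2+V_5^2)\le C_\la\cE_n(z,t_{k'})+C_\la\sigma\sum_{k'<i\le k}a_{n-1,i}(z).
\end{equation}

To use \eqref{rec} we must know that a stage has almost no energy when it enters the range of (B1). We claim that
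\begin{equation}\label{start}
\cE_{k+J}(u,t_k)\le\la^{250J}\qquad(k\ge0).
\end{equation}
Let $k_0=\max(0,k-600J)$. If $k_0=0$, put $\tilde u=0$. Otherwise, let $\tilde u$ be the solenoidal solution of the linear problem
$$\tilde\rho D_t\tilde u=\Delta\tilde u-\nabla\tilde p,\qquad\tilde u(t_{k_0})=u(t_{k_0}),\qquad\tilde\rho=\rho_2+\vr1_{\cC_{i+J/2}}\ \text{ on }I_i .$$
Testing with $\tilde u_t$ gives
$$\frac d{dt}\|\nabla\tilde u\|_2^2+\int\tilde\rho|D_t\tilde u|^2\le\|\sqrt{\tilde\rho}\,u\|_\infty^2\|\nabla\tilde u\|_2^2 .$$
By (B4) and \eqref{H1}, the coefficient on the right has integral at most $2\la^J+C_J\rho_2\le\log2$ over each phase. So $\|\nabla\tilde u\|_2^2\le P(2\la)^{i-k_0}$ on $I_i$, in $i$-units. By Sobolev's inequality,
$$\cE_{k+J}(\tilde u,t_k)\le C_PM(2\la)^{600J}\le\la^{260J}.$$

The difference $z=u-\tilde u$ vanishes on $\cC_1$ at time $t_{k_0}$. During $I_i$ it solves \eqref{lin} in $\cC_{i+J/2}$, with the negligible force $f=(\vr-\rho)D_tu+\rho_2D_t\tilde u$. Put $c_{j,i}=a_{i+j,i}(z)$ for $i>k_0$, and $c_{j,k_0}=0$. The bound on $\tilde u$ gives $c_{J/2,i}\le\la^{-5J}$. Applying \eqref{rec} on a single phase gives
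$$c_{j,i}\le C_\la c_{j,i-1}+C_\la\sigma c_{j-2,i}\qquad(J/2+2\le j\le J).$$
By induction,
$$c_{J,k}\le\la^{-5J}(2C_\la)^{600J}(2C_\la\sigma)^{J/4}.$$
This is at most $\la^{260J}$ when $\sigma$ is small in terms of $\la$, and \eqref{start} follows.

We now take $z=u$ and $k'=\max(0,n-J)$ in \eqref{rec}. Together with \eqref{start}, (B1) and (B2), this gives the improved bound
\begin{equation}\label{B1+}
a_{k+j,k}(u)\le C_\la\sigma\la^{200j}\qquad(1\le j\le J).
\end{equation}
We record some consequences of \eqref{open}, \eqref{rec} and \eqref{B1+}. They hold in $n$-units for $t_{n-7J}\le t\le0$, with $s_e=0$ before $t_{n-J}$:
\begin{equation}\label{quiet}
\cE_n(t_{n-1})+\sup_{I_n}\cE_{n+1}+\int_{I_n}(V_4^2+V_5^2)+\Big(\int^{t_{n-1}}|s_e|\Big)^2\le C_\la\sigma,
\end{equation}
\begin{equation}\label{poise}
\sup_{I_n}\Big(\frac1\Pi\int\vr'|u|^2+E'\Big)+\int^0\|u-s_e\psi\|_{L^2(\text{slits})}dt\le\kappa .
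\end{equation}
The integrals over long times are summed phase by phase, using the decay in (B1) and \eqref{decay}.

\subsection{Charging a stage}

From now on $z=u$. We prove the following statement by induction on $n\ge1$.
\begin{itemize}
\item[$(P_n)$] In $n$-units and on $I_n\cup\dots\cup I_{n+J}$, there is a function $\bar V$ with
$$\bar V(t)=\mu_{n-1}\gamma_5(t-t_{n-1})+O(\la),\qquad\|V_\sA-\bar V\|_{L^2}\le C_\la\delta^{1/2}.$$
\end{itemize}
Assume $(P_n)$. Then $C^{-1}\le\bar V\le2$ and $\int|V_\sA|\le C$. By \eqref{energy}, \eqref{jdot}, \eqref{quiet} and \eqref{sob},
\begin{equation}\label{B2+}
a_n(u,I_n\cup\dots\cup I_{n+J})\le C .
\end{equation}
This constant is absolute. We choose $A$ to be more than twice as large.

On $I_n$, the system \eqref{circuit} can be solved explicitly, because of \eqref{quiet}. Up to uniform errors $C_\la\sigma^{1/2}$, the functions $q_1$, $q_2+q_3$ and $q_2-q_3$ are the convolutions of $V_\sA1_{I_n}$ with $e^{-\la\tau}$, $e^{-\la\tau}$ and $e^{-(\la+2/\la)\tau}$, $\tau>0$. Since $h_n=h(\mu_{n-1})$, we get $q_1=1+O(\la)$ on $[-\la,0]$. So $\mu_n$ is the actual mean of $Q_1$ on that interval, and
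\begin{equation}\label{charged}
|q(0)-\mu_n(1,\tfrac12,\tfrac12)|\le C\la .
\end{equation}
Only the bound $\bar V\le2$ enters this constant, so errors do not accumulate with $n$. For $n=0$, \eqref{charged} holds by the choice of $u_0$.

We also need to know that the valves see almost no backward flow. Up to $C_\la\sigma^{1/2}$, the functions $s_4$ and $s_5$ are the convolutions of $V_\sA1_{I_n}$ with the nonnegative kernels
$$e^{-\la\tau}(1+e^{-2\tau/\la}),\qquad\tfrac12e^{-\la\tau}(1-e^{-2\tau/\la}).$$
For each kernel, the $L^2(0,\tau)$ norm is at most $C_\la\tau^{-1/2}$ times the $L^1(0,\tau)$ norm. By $(P_n)$, the convolutions are therefore nonnegative once $t-t_{n-1}\ge C_\la\delta$. Before that time they are at least $-C_\la\delta$. With \eqref{quiet}, this gives
\begin{equation}\label{back}
\int^0(s_e)_-\le C_\la(\delta^2+\sigma^{1/2})\le\delta,\qquad\int^0|s_e|\le C_\la .
\end{equation}

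\subsection{Closing the valves}

Fix a valve of stage $n\ge1$, and let $\nu=1-N^{-8}\vr_F\in[0,1]$. This is the fraction of light fluid, and it is transported by $u$.

\emph{The heavy fluid arrives on time.} Consider the particles that at $t=0$ lie in the slits, with $-\frac12\sigma^{-2}<x_3<-4\delta$. We claim that $\nu=0$ on all of them outside a set of measure $2\delta$.

Call such a particle \emph{good} if it lies in $\cK_3$ throughout $[t_{n-7J},0]$. A particle followed backwards in time can fail to be good in three ways.
\begin{itemize}
\item[-] It reaches $x_3=-3\delta$. It then crosses the layer $-4\delta<x_3<-3\delta$ downwards in forward time. By \eqref{poise} and \eqref{back}, these particles have measure at most $\delta^{-1}\iint_{\rm layer}(u_3)_-\le\delta+\kappa$.
\item[-] It reaches the lower end of $\cK_3$. The flow $s_e\phi e_3$ moves a particle by at most $C_\la\ll\sigma^{-2}$. So by \eqref{poise} these particles have measure $\kappa$.
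\item[-] It comes within $3d_0$ of the wall. By Hardy's inequality and \eqref{wall}, the integral of $|u|/\max(\dist(x,W_n),d_0)$ over the slits and over time is at most $C_N$. This controls the variation of the logarithm of the distance along trajectories. So these particles have measure at most $C_N(d_0^{1/2}+|\log d_0|^{-1})$.
\end{itemize}

Call a label in $\cK_1$ \emph{faithful} if $g_n=1$ and $|X-\bar X|<d_0/3$ until $X$ leaves $\cK_1$. By \eqref{rare} and \eqref{rigid}, the other labels have measure at most $C_{d_0}\eps^3$. So the circles on which they occupy a fraction larger than $\eps$ have total measure at most $C_{d_0}\eps^2$.

Take a good and faithful particle on any of the remaining circles. Since $\bar X$ commutes with rotations, every faithful particle of that circle stays within $2d_0/3$ of $\cK_3$, and hence in $\cK_2$. Thus $g=1$ on these particles and $\bar g\ge1-\eps$. By \eqref{rule}, $\nu=0$ on our particle. The claim follows.

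\emph{The valve blocks.} On the passage, define $\Theta=(1+2\sigma^2x_3)_+^2$ for $x_3\le0$ and $\Theta=1$ for $0\le x_3\le1$. Let $\Theta$ decrease linearly to zero on $[1,N^5-1]$ and vanish afterwards. Let $m(t)$ be the integral of $\nu\Theta$ over the passage. The disc and the neck have volume at most $C\delta$, so the claim gives $m(0)\le C\delta$.

By the transport equation and \eqref{wall},
$$\dot m+Q_e=\int_{\rm slits}\nu u_3\Theta'+\frac1{(N^5-2)N^8}\int_{\text{neck},\ 1<x_3<N^5-1}\vr_Fu_3+\so .$$
By \eqref{slit}, the first term on the right is at most $C(\sigma m\cN)^{1/2}$. The neck has volume at most $CN^{-1}$, so the energy bound shows that the second term is at most
$$CN^{-13}\big(N^8N^{-1}\big)^{1/2}(A\Pi)^{1/2}\le C_\sigma N^{-1/2}.$$
In other words, there is not enough energy to push the heavy fluid through the neck. Since $\int_0(|Q_e|+\cN)\le C_\la$, we first find $m\le C_\la$. Integrating again and using $m\ge0$, we get
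\begin{equation}\label{block}
y_e(t):=C\delta-\int_0^tQ_e\ge0\qquad(0\le t\le t_{n+J+1},\ e=4,5).
\end{equation}

Moreover, the valves cannot supply energy. Indeed, \eqref{group} and \eqref{poise} give
\begin{equation}\label{passive}
\int_0^t(V_4Q_4+V_5Q_5)\ge-\kappa .
\end{equation}
Both \eqref{block} and \eqref{passive} are trivial for $n=0$.

\emph{The next pulse.} Let $n\ge0$. On $[0,t_{n+J+1}]$, let $(\bar q,\bar V_4,\bar V_5)$ solve \eqref{circuit} exactly, with $Q_4=Q_5=0$, with the actual functions $V_\sA$ and $q^+$, and with $\bar q(0)=q(0)$.

This interval has length at most $2h_+\la^2$. By \eqref{persist}, $\int\cN\le CA/\la$ on it. Since $V_\sA^2\le2\la\cN$, we get $\int|V_\sA|=O(\la)$. Also $\la q^+=O(\la)$ by (B2). In the time variable $\tau=t/\la^2$, the vector
$$\mathsf x=(\bar q_1+\bar q_2-\bar q_3,\ \bar q_3)$$
thus solves $\mathsf x'=-\mathsf M\mathsf x$ up to an error $O(\la)$ in $L^1$. By \eqref{charged} and \eqref{gamma},
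\begin{equation}\label{ideal}
\la^2\bar V_e=\mu_n\gamma_e(\tau)+O(\la)\ge C^{-1},\qquad\int|\partial_t\bar V_e|\le C_\la\qquad(e=4,5).
\end{equation}

We subtract the two systems and multiply by $q-\bar q$. This gives
$$\frac12\frac d{dt}|q-\bar q|^2+\la^2\sum_e(V_e-\bar V_e)^2\le\sum_e(\bar V_e-V_e)Q_e+o(1)(1+\cN).$$
We integrate in time, use \eqref{passive}, and integrate $\bar V_eQ_e=-\bar V_e\dot y_e$ by parts. We obtain
$$\la^2\sum_e\int_0^t(V_e-\bar V_e)^2+\sum_e\bar V_ey_e(t)\le C_\la\delta+\sum_e\int_0^t|\partial_t\bar V_e|\,y_e .$$
By \eqref{block} and \eqref{ideal}, Gr\"onwall's inequality applies. It gives $\|V_5-\bar V_5\|_{L^2}\le C_\la\delta^{1/2}$. Since $V_\sA^+=\la^2V_5+\so$, this is $(P_{n+1})$, with constants that do not depend on those in $(P_n)$. The case $n=0$ starts the induction.

\subsection{End of the proof}\label{s:end}

The bounds (B1), (B2) and (B3) are improved by a factor of two by \eqref{B1+}, \eqref{B2+} and \eqref{H1}.

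For (B4) we work in $k$-units and put $\cC=\cC_{k+J/2}$. By (B1) and \eqref{H1},
$$\int_{I_k}\|u\|^2_{L^6(\cC)}\le C_N\la^{100J},\qquad\int_{I_k}\|\nabla^2u\|_2^2\le3MP,\qquad\int_{I_k}\|\nabla^2u\|_6\le C_PM^4 .$$
The last bound comes from Proposition \ref{local}, rescaled with $r\asymp M^{-2}P^{-1}$. We combine them with the interpolation inequalities
\begin{align*}
\|u\|^2_{L^\infty(\cC)}&\le C_G\|u\|_{L^6(\cC)}\big(\la^{-J}\|u\|_{L^6(\cC)}+\|\nabla^2u\|_2\big),\\
\|\nabla u\|_{L^\infty(\cC)}&\le C_G\big(\la^{-J}\|u\|_{L^6(\cC)}+\|u\|_{L^6(\cC)}^{1/4}\|\nabla^2u\|_6^{3/4}\big).
\end{align*}
For $J$ large we find
\begin{equation}\label{B4+}
\int_{I_k}\|u\|^2_{L^\infty(\cC)}\le\la^{40J},\qquad\int_{I_k}\|\nabla u\|_{L^\infty(\cC)}\le1 .
\end{equation}

Suppose that $t^*<T$. Then the solution exists beyond $t^*$, and we have shown that $\Xi(t^*)\le1/2$. The function $\Xi$ is continuous except at the instants $t_k$, where the suprema belonging to the next phase first appear. By \eqref{B1+}, their initial values are also less than half of the allowed bounds; for $j=J$ we use in addition $\cE_{n+1}\le\la^{-1}\cE_n$. So $\Xi<1$ slightly beyond $t^*$, a contradiction. Hence $t^*=T$, and all the estimates above hold in every phase.

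On $I_k$ we have $T-t\asymp\la^{2k}$. Therefore \eqref{H1} and \eqref{crude} give the two upper bounds of the theorem.

In the original variables, the mean flux through tube $1$ of stage $n$ just before $t_n$ is $\mu_n\la^n\ge0.9\la^n$. The section of that tube has area $|\Sigma_1|\la^{2n}$. Hence the supremum of $|u|$ on $\cC_n\times I_n$ is at least $C_G^{-1}\la^{-n}$. So $u$ is unbounded near $(0,T)$, and $T^*=T$. Integrating \eqref{leray} from $t$ to $T$ gives the lower bound for $\|\nabla u(t)\|_2$.

It remains to locate the balls. Each $D_0^n$ consists of finitely many, and all the closures are disjoint. Take two particles that carry mass from stages of index at least $n>7J$. By (C2), at time $t_{n-7J}$ they are within $C_J\la^n$ of each other. In each phase $k\le n-7J$ they both lie in the convex set $\cC_{k+J/2}$. By \eqref{B4+}, their initial distance is at most $C_J(3\la)^n$. The balls of $D_0^n$ lie within $2\iota^{n+2}$ of such particles. So they accumulate at a single point, and the proof is complete. \qed

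\end{document}
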